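\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On Weyl's Spectral Theorem in Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the Laplacian on the universal cover of any closed negatively curved manifold has a band of purely absolutely continuous spectrum at the bottom of its spectrum. The same holds for every symmetric, finitely supported random walk on a non-elementary hyperbolic group. On this band we construct a Fourier transform whose Plancherel density is given by Weyl's formula. The main step is to continue the Green's function analytically around the bottom of the spectrum, by treating the resolvent equation as a Cauchy--Kovalevskaya problem.
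\end{abstract}

\section{Introduction}

This paper concerns a theorem of Weyl on continuous spectrum, and what becomes of it when the geometry at infinity has no continuous symmetry.

Consider a Sturm--Liouville operator on a half-line whose coefficients tend rapidly to those of $-d^2/dx^2$. For $\lambda>0$, a real eigenfunction $F_\lambda$ satisfying the boundary condition is asymptotic to $c(\lambda)\Phi_\lambda+\overline{c(\lambda)\Phi_\lambda}$, where $\Phi_\lambda(x)=\lambda^{-1/4}e^{i\sqrt\lambda x}$ is the outgoing wave whose flux $\Im(\overline\Phi_\lambda\Phi_\lambda')$ equals one. Weyl \cite{Weyl} showed that the positive spectrum is absolutely continuous, and that the $F_\lambda$ enter the eigenfunction expansion with density
\begin{equation}\label{eq-weyl}
\frac1{4\pi}\,\frac{d\lambda}{|c(\lambda)|^2}.
\end{equation}
Higson and Tan \cite{HT} explained this formula by comparing the operator with a translation-invariant model at infinity. Their argument covers the hyperbolic plane, and their aim was a geometric method that would reach further. Related methods now apply to large classes of homogeneous spaces \cite{SV,DKKS}.

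All of these arguments need a model at infinity that is more symmetric than the space itself. If the hyperbolic plane is replaced by the universal cover of a surface of variable curvature, or by the Cayley graph of a surface group, then no such model is available: the space looks the same far away as it does near the origin. We shall prove that Weyl's theorem nevertheless survives at the bottom of the spectrum. Two cases will be treated together.

\smallskip
\noindent\emph{The manifold case.} $X$ is the universal cover of a closed connected Riemannian manifold of negative sectional curvature, $\Gamma$ is the fundamental group, and $D$ is the positive Laplacian on $L^2(X)$.

\smallskip
\noindent\emph{The group case.} $X=\Gamma$ is a non-elementary hyperbolic group with counting measure, $\mu$ is a symmetric probability measure on $\Gamma$ with finite generating support, and $Df(x)=f(x)-\sum_g\mu(g)f(xg)$.
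\smallskip

Fix a point $o\in X$, and let $\overline X=X\cup\partial X$ be the Gromov compactification. Let $\lambda_0>0$ be the bottom of the spectrum of $D$, let $E$ be its projection-valued measure, and let $G_z(x,y)$ be the kernel of $(D-z)^{-1}$, with $x\ne y$ understood in the manifold case. Test functions are smooth and compactly supported in the manifold case, and finitely supported in the group case. If $D\Phi=\lambda\Phi$ away from $o$, with $\lambda$ real, then the \emph{flux} of $\Phi$ is
\[
\Im\int_{\partial\Omega}\overline\Phi\,\partial_n\Phi
\qquad\text{or}\qquad
\Im\sum_{x\in\Omega,\ y\notin\Omega}\mu(x^{-1}y)\,\overline{\Phi(x)}\,\Phi(y),
\]
where $\Omega$ is any smooth bounded domain, or any finite set, containing $o$.

\begin{theorem}\label{thm-main}
In both cases there is an interval $I=(\lambda_0,\lambda_0+\varepsilon)$, with $\varepsilon>0$, for which the following hold.
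\begin{enumerate}[\rm (i)]
\item The spectrum of $D$ contains $I$, and it is purely absolutely continuous on $I\cup\{\lambda_0\}$.
\item For $\lambda\in I$ and $\xi\in\partial X$ the limits
\[
G^+_\lambda(x,y)=\lim_{\delta\searrow0}G_{\lambda+i\delta}(x,y),\qquad
K_\lambda(x,\xi)=\lim_{w\to\xi}\frac{G^+_\lambda(x,w)}{G^+_\lambda(o,w)}
\]
exist and are nonzero, and $K_\lambda(\cdot,\xi)$ is a $\lambda$-eigenfunction of $D$.
\item There are probability measures $\nu_\lambda$ on $\partial X$ and numbers $c(\lambda)\neq0$ such that
\[
F_\lambda(x):=\int_{\partial X}K_\lambda(x,\xi)\,d\nu_\lambda(\xi)=c(\lambda)\Phi_\lambda(x)+\overline{c(\lambda)\Phi_\lambda(x)},
\]
where $\Phi_\lambda$ is the positive multiple of $G_\lambda^+(o,\cdot)$ with flux one, and such that, writing $\hat f(\lambda,\xi)=\int_XK_\lambda(x,\xi)f(x)\,dx$,
\[
\|E(J)f\|^2=\frac1{4\pi}\int_J\int_{\partial X}|\hat f(\lambda,\xi)|^2\,d\nu_\lambda(\xi)\,\frac{d\lambda}{|c(\lambda)|^2}
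\]
for all test functions $f$ and all Borel sets $J\subseteq I$.
\item The map $E(I)f\mapsto\hat f$ extends to a unitary from $E(I)L^2(X)$ onto the direct integral of the spaces $L^2(\partial X,\nu_\lambda)$ with respect to \eqref{eq-weyl}.
\item The function $(\lambda-\lambda_0)^{-1/2}|c(\lambda)|^{-2}$ extends to a positive real-analytic function on $I\cup\{\lambda_0\}$.
\end{enumerate}
\end{theorem}

In constant curvature $F_\lambda$ is the spherical function, and (iii) and (iv) are the Plancherel theorem of Harish-Chandra and Helgason \cite{Helgason}. Theorem~\ref{thm-main} rests on the following result, in which the radius $s_0$ does not depend on $x$ and $y$.

\begin{theorem}\label{thm-green}
There is $s_0>0$ such that each function $s\mapsto G_{\lambda_0-s^2}(x,y)$, defined for small $s>0$, extends to a nowhere vanishing holomorphic function on the disc $|s|<s_0$.
\end{theorem}

Here is the idea of the proof. The resolvent identity says that $u=\log G_\lambda$ satisfies the autonomous equation
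\begin{equation}\label{eq-resolvent}
\frac{\partial u}{\partial\lambda}(x,y)=\int_Xe^{u(x,w)+u(w,y)-u(x,y)}\,dw .
\end{equation}
The integral diverges at $\lambda_0$. We shall show that its quotient by $\int e^{2u(o,w)}dw$ extends holomorphically to a full complex neighborhood of $\log G_{\lambda_0}$, in a space of kernels that are additive along geodesics up to exponentially small corrections. After a change of the time variable, \eqref{eq-resolvent} therefore becomes a nonsingular equation. Its right-hand side does not preserve the rate of decay of the corrections, since it turns $e^{-\alpha n}$ into $ne^{-\alpha n}$. But this is exactly the loss that the Cauchy--Kovalevskaya theorem allows. The solution runs through the critical point, and then in imaginary directions along the spectrum.

For trees and free groups, results of this kind are known, because cut points make the Green's function algebraic; see \cite{Aomoto,Lalley,ABS}, and \cite{FS} for a Plancherel formula. For Hadamard manifolds, absolute continuity is known under additional convexity, harmonicity or homogeneity hypotheses \cite{Xavier,BMP}. In our generality, the strongest earlier results that we know of are the local limit theorems of Gou\"ezel \cite{Gouezel} and Ledrappier--Lim \cite{LL}, which build on work of Ancona \cite{Ancona} and Gou\"ezel--Lalley \cite{GL}. They determine the leading singularity of $G_\lambda$ as $\lambda$ increases to $\lambda_0$ along the real axis, which does not rule out purely singular spectrum. As far as we know, the existence of any absolutely continuous spectrum is new even for the standard Cayley graph of a surface group of genus two.

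The estimates in those papers are the input to our proof, and the idea of studying \eqref{eq-resolvent} with a transfer operator comes from \cite{GL}. What is added here is that \eqref{eq-resolvent} closes up into a holomorphic equation.

Section~\ref{sec-kernels} constructs the spaces of kernels and estimates the right-hand side of \eqref{eq-resolvent}. Theorem~\ref{thm-green} is proved in Section~\ref{sec-continuation} and Theorem~\ref{thm-main} in Section~\ref{sec-plancherel}. Section~\ref{sec-higher} comments on the rest of the spectrum, and an appendix states the estimates that we borrow.

\section{Almost Additive Kernels}\label{sec-kernels}

In the manifold case let $d$ be the Riemannian distance, multiplied by a constant so that $(X,d)$ is CAT$(-1)$. In the group case let $d$ be a sufficiently small multiple of the Green metric $\log(G_0(x,x)/G_0(x,y))$, which is roughly geodesic and quasi-isometric to a word metric \cite{BHM}. Put
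\[
(x|y)_p=\tfrac12\bigl(d(x,p)+d(y,p)-d(x,y)\bigr),\qquad (x|y)=(x|y)_o,\qquad |x|=d(o,x).
\]
By \cite{NS}, in both cases
\begin{equation}\label{eq-strong}
e^{-(x|y)_p}\le e^{-(x|z)_p}+e^{-(z|y)_p}.
\end{equation}
So $d$ is hyperbolic with constant $\log2$, and $(x|y)$ extends continuously to $\overline X\times\overline X$, with values in $[0,\infty]$. From now on, geodesics are rough geodesics for $d$. We shall use three standard facts, each valid up to a bounded additive error: four points span a tree; $(x|y)_p$ is the distance from $p$ to a geodesic $[x,y]$; and every point lies on a ray from $o$.

For a kernel $u\colon X\times X\to\C$ and a quadruple $(x,x';y,y')$, put
\begin{align*}
\square u&=u(x,y)-u(x,y')-u(x',y)+u(x',y'),\\
n&=(x|x')_p+(y|y')_p-\max\bigl\{(x|y)_p+(x'|y')_p,\ (x|y')_p+(x'|y)_p\bigr\}.
\end{align*}
The number $n$ does not depend on $p$. Up to a bounded error, $|n|$ is the length of the central segment of the tree spanned by the quadruple, and $n$ is positive when that segment separates $\{x,x'\}$ from $\{y,y'\}$.

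\begin{definition}
For $0<\alpha\le1$, let $\omega_\alpha(n)=e^{-\alpha n}$ if $n\ge0$ and $\omega_\alpha(n)=1+|n|$ if $n<0$. Denote by $B_\alpha$ the Banach space of symmetric, $\Gamma$-invariant, Borel kernels for which
\[
\|u\|_\alpha=\sup_x|u(x,x)|+\sup_{x,x',y,y'}|\square u|/\omega_\alpha(n)<\infty .
\]
\end{definition}

The norms increase with $\alpha$. The quadruples $(x,y;x,y)$ and $(x,p;y,p)$ give
\begin{equation}\label{eq-additive}
\begin{aligned}
|u(x,y)|&\le(2+d(x,y))\,\|u\|_\alpha,\\
|u(x,y)-u(x,p)-u(p,y)|&\le(2+(x|y)_p)\,\|u\|_\alpha .
\end{aligned}
\end{equation}
If the four products $(x|y)$, $(x|y')$, $(x'|y)$, $(x'|y')$ are at most $A$, then
\begin{equation}\label{eq-box}
|\square u|\le C_A\|u\|_\alpha\,e^{-\alpha(x|x')}e^{-\alpha(y|y')}.
\end{equation}
The metric $d$ itself belongs to $B_1$, because \eqref{eq-strong} gives $|\square d|\le2\log(1+e^{-n})$.

The Green's function of a manifold is singular on the diagonal, and we shall carry the singularity as a fixed factor $k$. In the group case put $k=1$. In the manifold case put $k=\max(1,d^{2-\dim X})$ if $\dim X\ge3$, and $k=\max(1,-\log d)$ if $\dim X=2$. Then $k=1$ where $d\ge1$, the integrals of $k(x,\cdot)$ over balls of a fixed radius are uniformly bounded, and
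\begin{equation}\label{eq-3g}
k(x,w)k(w,y)\le Ck(x,y)\bigl(k(x,w)+k(w,y)\bigr).
\end{equation}
In the manifold case, any expression that is divided by $k(x,y)$ is defined to be zero when $x=y$.

We also need spaces of functions that are H\"older continuous at infinity. For a Borel function $F$ on $X^j$ and $S\subseteq\{1,\dots,j\}$, let $\Delta_SF$ be the iterated difference of $F$ between $x_i$ and $x_i'$ in the variables $i\in S$. Put
\[
N_\alpha(F)=\sum_S\ \sup\ |\Delta_SF|\prod_{i\in S}e^{\alpha(x_i|x_i')},
\]
where $S=\emptyset$ contributes $\|F\|_\infty$. By the Leibniz rule, the functions with finite norm form a Banach algebra $\cA^j_\alpha$, which is preserved by $\Gamma$. In estimating $N_\alpha(F)$ we may assume that $(x_i|x_i')\ge L$ for all $i\in S$, where $L$ is any fixed constant. Indeed if this fails for some $i$, then we can bound $\Delta_SF$ by two terms $\Delta_{S\setminus\{i\}}F$.

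Fix $\beta\in(0,1)$, to be specified in the next section. Let $\cC=\cA^1_\beta$, and let $\cM$ be the norm closure in $\cC^*$ of the finite complex Borel measures on $X$. For $u\in B_\beta$, let $m_u$ be the measure $e^{2u(o,w)}dw$. The result of this section is the following.

\begin{proposition}\label{prop-field}
There is a map $V(u,\nu,\kappa)$, linear in $(\nu,\kappa)\in\cM\times\C$, with these properties.
\begin{enumerate}[\rm (i)]
\item If $\beta\le\alpha'<\alpha\le1$, then $V\colon B_\alpha\times\cM\times\C\to B_{\alpha'}$ is holomorphic, and
\[
\|V(u,\nu,\kappa)\|_{\alpha'}\le\frac{M(\|u\|_\alpha)}{\alpha-\alpha'}\,\bigl(\|\nu\|+|\kappa|\bigr),
\]
where $M$ is an increasing function that does not depend on $\alpha$ or $\alpha'$.
\item If $m_u$ is a finite measure, then
\[
V(u,m_u,1)(x,y)=\frac1{k(x,y)}\int_Xk(x,w)k(w,y)\,e^{u(x,w)+u(w,y)-u(x,y)}\,dw.
\]
\end{enumerate}
\end{proposition}

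We shall cut the integral into pieces according to the center of the triangle $x,y,w$. One lemma estimates the pieces and a second reassembles them. For each $A>0$ fix a smooth function $\varphi_A\colon\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,A]$ and $0$ on $[A+1,\infty)$. Put
\[
\chi_A(x,y)=\varphi_A((x|y)),\qquad b_u(x,y)=u(x,y)-u(x,o)-u(o,y).
\]

\begin{lemma}\label{lem-local}
The function $\chi_A$ belongs to $\cA^2_1$, and $N_\alpha(\chi_Ab_u)\le C_A\|u\|_\alpha$ for all $u\in B_\alpha$.
\end{lemma}

\begin{proof}
Take $L=A+10$, and consider the one, two or four points of $X^2$ that occur in a difference $\Delta_S$. If $\chi_A$ is nonzero at one of them, then by hyperbolicity the Gromov product is at most $A+3$ at all of them. There $b_u$ is bounded by \eqref{eq-additive}. Its first and second differences satisfy the required bounds by \eqref{eq-box}, applied to $(x,x';y,o)$, $(x,o;y,y')$ and $(x,x';y,y')$. The same holds with $\alpha=1$ for $(x|y)=-\frac12b_d(x,y)$, and hence for $\chi_A$, since $\varphi_A$ has two bounded derivatives. Now use the Leibniz rule.
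\end{proof}

\begin{lemma}\label{lem-sum}
Let $\beta\le\alpha'<\alpha\le1$. If $W\in\cA^2_\alpha$ is symmetric and vanishes where $(x|y)>A$, then the kernel $v(x,y)=\sum_{g\in\Gamma}W(g^{-1}x,g^{-1}y)$ satisfies
\[
\|v\|_{\alpha'}\le C_A(\alpha-\alpha')^{-1}N_\alpha(W).
\]
\end{lemma}

\begin{proof}
The term indexed by $g$ vanishes unless $p=go$ is within a bounded distance of $[x,y]$. In particular $|v(x,x)|\le CN_\alpha(W)$. The contribution of $g$ to $\square v$ vanishes unless $p$ is within a bounded distance of the tree spanned by the quadruple, and it is at most
\[
N_\alpha(W)\exp\bigl(-\alpha(x|x')_p-\alpha(y|y')_p\bigr).
\]
Let $n^+=\max(n,0)$. If $p$ is near the central segment, then $(x|x')_p+(y|y')_p\ge n^+-C$. If $p$ is near one of the four legs, at distance $j$ from the central segment, then $(x|x')_p+(y|y')_p\ge n^++j-C$. There are boundedly many $g$ for each unit of length, so
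\[
|\square v|\le CN_\alpha(W)(1+|n|)e^{-\alpha n^+}.
\]
Finally, $(1+n)e^{-(\alpha-\alpha')n}\le2/(\alpha-\alpha')$ for $n\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-field}]
Choose $A$ so large that every triple of points has a $\Gamma$-translate whose three Gromov products are at most $A$. Put
\[
\chi(x,y,w)=\chi_A(x,y)\chi_A(x,w)\chi_A(y,w),
\]
and write $\chi^g(x,y,w)=\chi(g^{-1}x,g^{-1}y,g^{-1}w)$. Where $\chi^g\ne0$, the point $go$ is within a bounded distance of the center of the triple. So $\chi\chi^g=0$ for all but finitely many $g$, and
\[
\theta=\chi\int_0^1\prod_{g\ne1}(1-t\chi^g)\,dt
\]
is a symmetric element of $\cA_1^3$. Moreover $\sum_g\theta^g=1-\prod_g(1-\chi^g)=1$.

Let $b=\chi_{A+1}b_u$ and
\[
F_u(x,y,w)=\theta(x,y,w)\exp\bigl(b(x,w)+b(w,y)-b(x,y)\bigr).
\]
By Lemma~\ref{lem-local}, $u\mapsto F_u$ is an entire map $B_\alpha\to\cA^3_\alpha$ that is bounded on bounded sets, uniformly in $\alpha$. Since $b=b_u$ on the support of $\theta$,
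\begin{equation}\label{eq-F}
F_u(x,y,w)\,e^{2u(o,w)}=\theta(x,y,w)\,e^{u(x,w)+u(w,y)-u(x,y)}.
\end{equation}
Define
\[
W(x,y)=\frac1{k(x,y)}\Bigl[\nu\bigl(F_u(x,y,\cdot)\bigr)+\kappa\int_X\bigl(k(x,w)k(w,y)-1\bigr)F_u(x,y,w)\,dm_u(w)\Bigr].
\]
This is symmetric, and it is Borel because $\nu$ is a norm limit of measures.

Note that $|x|\le(x|y)+d(x,y)$ for all $x$ and $y$. Hence the integrand vanishes unless $|w|\le A+2$, and $W$ is bounded by \eqref{eq-3g}. For the same reason, if $|x|\ge A+3$ then $k(x,y)=k(x,w)=1$ on the support of $\theta$. So when we take differences in $x$, with $L=A+3$, the variable $x$ enters $W$ only through $F_u$, and likewise for $y$. Since $\beta\le\alpha$, the differences of $F_u$ in $x$ and $y$ satisfy their bounds in the norm of $\cC$ as functions of $w$. Therefore
\[
N_\alpha(W)\le M(\|u\|_\alpha)\bigl(\|\nu\|+|\kappa|\bigr),
\]
and $W\in\cA^2_\alpha$ depends holomorphically on $(u,\nu,\kappa)$.

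Put $V(u,\nu,\kappa)(x,y)=\sum_gW(g^{-1}x,g^{-1}y)$. Then (i) follows from Lemma~\ref{lem-sum}, and (ii) follows from \eqref{eq-F} and $\sum_g\theta^g=1$.
\end{proof}

\section{Continuation of the Green's Function}\label{sec-continuation}

For $0\le\lambda\le\lambda_0$ write $G_\lambda=ke^{u_\lambda}$ with $u_\lambda$ real, where $G_{\lambda_0}$ is the increasing limit of the $G_\lambda$. In the manifold case put $u_\lambda(x,x)=0$. Let $u_*=u_{\lambda_0}$, and let $\eta(\lambda)$ be the total mass of $m_{u_\lambda}$. The following restates results of Gou\"ezel and Ledrappier--Lim; see the appendix.

\begin{proposition}\label{prop-input}\leavevmode
\begin{enumerate}[\rm (i)]
\item For some $\alpha_0\in(0,1]$, the family $\{u_\lambda\}_{0\le\lambda\le\lambda_0}$ is bounded in $B_{\alpha_0}$.
\item $\int_{|w|\le T}e^{2u_*(o,w)}dw\le CT$ for all $T\ge1$.
\item $\eta(\lambda)\asymp(\lambda_0-\lambda)^{-1/2}$ as $\lambda\nearrow\lambda_0$.
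\end{enumerate}
\end{proposition}

Take $\beta=\alpha_0/2$. We shall prove the following strong form of Theorem~\ref{thm-green}.

\begin{theorem}\label{thm-continuation}
There is a holomorphic map $s\mapsto u^s$ from a disc $|s|<s_0$ into $B_\beta$ such that $u^s=u_{\lambda_0-s^2}$ for $0\le s<s_0$.
\end{theorem}

The resolvent identity and Proposition~\ref{prop-field}(ii) give, pointwise on $X\times X$,
\begin{equation}\label{eq-real-ode}
\partial_\lambda u_\lambda=V(u_\lambda,m_{u_\lambda},1)\qquad(\lambda<\lambda_0).
\end{equation}
For $\beta\le\alpha<\alpha_0$, the right-hand side has norm at most $C_\alpha(1+\eta(\lambda))$ in $B_\alpha$, and this bound is integrable. So $\lambda\mapsto u_\lambda$ is continuous from $[0,\lambda_0]$ to $B_\alpha$.

The only singular ingredient in \eqref{eq-real-ode} is the measure $m_u$. We shall show that it can be continued once it has been normalized.

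\begin{proposition}\label{prop-measure}
There are a ball $\cU\subseteq B_\beta$ centered at $u_*$ and bounded holomorphic maps $\kappa\colon\cU\to\C$ and $\nu\colon\cU\to\cM$ such that
\[
\kappa(u)\,m_u(1)=1\quad\text{and}\quad\nu(u)=\kappa(u)\,m_u
\]
whenever $u\in\cU$ and $m_u$ is a finite measure.
\end{proposition}

The proof is a variant of Ruelle's Perron--Frobenius theorem \cite{PP}. Our transfer operator acts directly on $\cC$, with no symbolic coding, and this makes it irreducible.

Every $f\in\cC$ has limits at the points of $\partial X$. Write $\|f\|_\partial$ for the maximum modulus of these limits, and $[f]$ for the H\"older seminorm, so that $N_\beta(f)=\|f\|_\infty+[f]$. Restriction $\cC\to C(\partial X)$ is compact by the Arzel\`a--Ascoli theorem, and it has dense range by the Stone--Weierstrass theorem, since $\cC$ contains the functions $e^{-(\,\cdot\,|\xi)}$. Because every point is near a ray from $o$,
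\begin{equation}\label{eq-interior}
|f(w)|\le\|f\|_\partial+C[f]e^{-\beta|w|}.
\end{equation}

Let $A$ be a large constant, depending only on the geometry, and let $T$ be much larger still. Both will be fixed below. Let $\Sigma$ be the finite set of $g\in\Gamma$ with $T-A\le|go|\le T+A$, and for $g\in\Sigma$ put
\[
\chi_g(z)=\varphi_A\bigl((o|z)_{go}\bigr),\qquad \psi_g=\chi_g\Big/\max\Bigl(1,\sum_{h\in\Sigma}\chi_h\Bigr).
\]
These functions belong to $\cC$. The sum $\psi=\sum_g\psi_g$ takes values in $[0,1]$, vanishes near $o$, and equals $1$ outside a bounded set if $A$ is large. For $u\in B_\beta$ and $f\in\cC$ define
\begin{gather*}
(\cL_uf)(w)=\sum_{g\in\Sigma}a_g(w)f(gw),\qquad a_g(w)=\psi_g(gw)\,e^{2u(o,gw)-2u(o,w)},\\
r_u(f)=\int_X(1-\psi)f\,dm_u .
\end{gather*}
The weight $a_g(w)$ vanishes unless $(g^{-1}o|w)\le A+1$, and it is nonzero if $(g^{-1}o|w)\le A$. On its support the exponent equals $2u(o,go)+2(\chi_{A+1}b_u)(g^{-1}o,w)$. So by Lemma~\ref{lem-local}, $\cL_u$ is a bounded operator on $\cC$ that depends holomorphically on $u$. The functional $r_u\in\cC^*$ also depends holomorphically on $u$. If $m_u$ is finite, then a change of variables gives
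\begin{equation}\label{eq-renewal}
m_u\circ(1-\cL_u)=r_u .
\end{equation}

Write $\cL=\cL_{u_*}$. Its weights are nonnegative, and the formula for $\cL f$ holds on all of $\overline X$. Call a sequence $g_1,\dots,g_j\in\Sigma$ \emph{admissible} at $w\in\overline X$ if the term $f(g_1\cdots g_jw)$ has positive weight in $(\cL^jf)(w)$.

\begin{lemma}\label{lem-irreducible}
The constant $A$ may be chosen, independently of $T$, so that the following holds. If $O\subseteq\overline X$ is a neighborhood of a point $\xi\in\partial X$, then for all large $j$ and all $w\in\overline X$ there is a sequence admissible at $w$ with $g_1\cdots g_jw\in O$.
\end{lemma}

\begin{proof}
Since $\Gamma$ fixes no point of $\partial X$, every $w\in\overline X$ satisfies $(w|\gamma w)<\infty$ for some $\gamma\in\Gamma$. By compactness and \eqref{eq-strong}, there are a finite set $Q\subseteq\Gamma$ and a constant $C$ such that for all $v,w\in\overline X$, some $\gamma\in Q$ satisfies $(v|\gamma w)\le C$.

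Choose $h_0=1,h_1,\dots,h_j\in\Gamma$ with $h_io$ within a bounded distance of the point at time $iT$ on a ray from $o$ to $\xi$. Choose $\gamma\in Q$ with $(h_j^{-1}o|\gamma w)\le C$, then replace $h_j$ by $h_j\gamma$ and put $z=h_jw$. A geodesic from $o$ to $z$ passes within a bounded distance of $h_jo$, and hence of each $h_io$. So $(h_{i-1}o|z)_{h_io}$ and $|d(h_{i-1}o,h_io)-T|$ are bounded by a constant that is independent of $T$. If $A$ exceeds this constant, then the sequence $g_i=h_{i-1}^{-1}h_i$ is admissible at $w$. Finally $(z|\xi)\ge jT-C'$, so $z\in O$ for large $j$.
\end{proof}

\begin{lemma}\label{lem-fredholm}
If $T$ is large, then $1-\cL$ is a Fredholm operator of index zero on $\cC$, and no nonzero element of its kernel vanishes on $\partial X$.
\end{lemma}

\begin{proof}
We have $a_g\le Ce^{2u_*(o,go)}$. So $\|\cL1\|_\infty\le CT$ by Proposition~\ref{prop-input}(ii) and \eqref{eq-additive}, with $C$ independent of $T$. If $a_g(w)$ and $a_g(w')$ are both nonzero, then
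\[
(gw|gw')=(w|w')+|go|-(g^{-1}o|w)-(g^{-1}o|w')\ge(w|w')+T',
\]
where $T'=T-3A-2$. Taking $w'=w$ gives $|gw|\ge|w|+T'$. Fix $T$ so large that $e^{-\beta T'}\max(1,\|\cL1\|_\infty)\le\frac12$. Then these inequalities and \eqref{eq-interior} give
\begin{equation}\label{eq-ly}
[\cL f]\le\tfrac12[f]+C\|f\|_\infty,\qquad
\|\cL^jf\|_\infty\le C_j\|f\|_\partial+C2^{-j}[f].
\end{equation}
(For the first estimate, a term in which $a_g(w)$ or $a_g(w')$ vanishes is bounded by $|a_g(w)-a_g(w')|\,\|f\|_\infty$.) The second estimate proves the assertion about the kernel.

Let $t\ge1$ and $h=(t-\cL)f$. The first estimate gives $[f]\le2[h]+2C\|f\|_\infty$. Since $f=t^{-j}\cL^jf+\sum_{i<j}t^{-i-1}\cL^ih$, the second gives
\[
\|f\|_\infty\le C_j'(\|f\|_\partial+\|h\|_\infty)+C2^{-j}[f].
\]
Taking $j$ large, we obtain $N_\beta(f)\le C''(N_\beta(h)+\|f\|_\partial)$. Restriction to $\partial X$ is compact, so $t-\cL$ has closed range and finite-dimensional kernel for every $t\ge1$. The index of a semi-Fredholm operator is locally constant, and $t-\cL$ is invertible for large $t$.
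\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-measure}]
Let $\ell\in\cC^*$ be a weak$^*$ cluster point of the probability measures $m_{u_\lambda}/\eta(\lambda)$ as $\lambda\nearrow\lambda_0$. Since $\eta(\lambda)\to\infty$, the functional $\ell$ is given by a probability measure on $\partial X$. Since $u_\lambda\to u_*$ in $B_\beta$, \eqref{eq-renewal} gives $\ell\circ\cL=\ell$. If $f\in\cC$ is nonnegative and not identically zero on $\partial X$, then $\cL^jf>0$ on $\partial X$ for large $j$ by Lemma~\ref{lem-irreducible}, and so $\ell(f)>0$.

Suppose that $h\in\cC$ is real and $\cL h=h$. Its positive part $h^+$ satisfies $\cL h^+\ge h^+$ and $\ell(\cL h^+-h^+)=0$, so $\cL h^+=h^+$ on $\partial X$. Therefore on $\partial X$ the function $h^+$ is either zero or everywhere positive, and the same goes for $(-h)^+$. By Lemma~\ref{lem-fredholm}, a real element of $\ker(1-\cL)$ that vanishes at one boundary point is zero. So the kernel has dimension at most one. It is nonzero, because the index is zero and $\ell$ annihilates the range.

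Thus the kernel is spanned by a function $h$ that is positive on $\partial X$ and has $\ell(h)=1$. In fact $h>0$ on $X$. To see this, note that in $h(w)=(\cL^jh)(w)$ the function $h$ is evaluated at points at distance at least $jT'$ from $o$, and that admissible sequences exist by Lemma~\ref{lem-irreducible}. Hence $r_{u_*}(h)>0$.

Consider the operators $R_uf=f-\cL_uf+\ell(f)1$, which have index zero at $u_*$. If $R_{u_*}f=0$, then applying $\ell$ gives $\ell(f)=0$, so $f$ is a multiple of $h$, and so $f=0$. Therefore $R_u$ is invertible for $u$ near $u_*$. The function $h_u=R_u^{-1}1$ equals $h$ at $u_*$. On a small ball $\cU$ we can now define bounded holomorphic maps
\[
\kappa(u)=\frac{1-\ell(h_u)}{r_u(h_u)},\qquad \nu(u)=\bigl(\kappa(u)r_u+\ell\bigr)\circ R_u^{-1}.
\]
If $m_u$ is finite, then $m_u\circ R_u=r_u+m_u(1)\ell$ by \eqref{eq-renewal}. Evaluating this at $h_u$ gives $\kappa(u)m_u(1)=1$, and then $\kappa(u)m_u=\nu(u)$.

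It remains to see that $\nu(u)\in\cM$. For small $t>0$, Proposition~\ref{prop-input}(ii) and \eqref{eq-additive} show that $m_u$ is finite for all $u$ in a neighborhood of $u_*-td\in\cU$. So the holomorphic map $\nu$ takes values in the closed subspace $\cM$ on an open set, and hence on all of $\cU$.
\end{proof}

We shall use the abstract Cauchy--Kovalevskaya theorem of Nirenberg and Nishida \cite{Nirenberg,Nishida}, in its form for complex time.

\begin{theorem}\label{thm-ck}
Let $\{B_\alpha\}_{\beta\le\alpha\le\alpha_0}$ be complex Banach spaces with $B_\alpha\subseteq B_{\alpha'}$ and $\|\cdot\|_{\alpha'}\le\|\cdot\|_\alpha$ for $\alpha'<\alpha$, and let $u_*\in B_{\alpha_0}$. Suppose that for all $\alpha'<\alpha$, a map $V$ sends the ball $\|u-u_*\|_\alpha<R$ holomorphically into $B_{\alpha'}$, with
\begin{equation}\label{eq-lipschitz}
\|V(u)-V(v)\|_{\alpha'}\le\frac{M\|u-v\|_\alpha}{\alpha-\alpha'},\qquad
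\|V(u_*)\|_{\alpha'}\le\frac M{\alpha_0-\alpha'}.
\end{equation}
Then there are $a>0$ and a solution of $u'(\tau)=V(u(\tau))$, $u(0)=u_*$, which for each $\alpha<\alpha_0$ is holomorphic from the disc $|\tau|<a(\alpha_0-\alpha)$ into the ball $\|u-u_*\|_\alpha<R$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-continuation}]
Put $V(u)=V(u,\nu(u),\kappa(u))$, and let $4R$ be the radius of $\cU$. By Propositions~\ref{prop-field} and~\ref{prop-measure}, $V$ is holomorphic on the ball $\|u-u_*\|_\alpha<4R$, and there $\|V(u)\|_{\alpha'}\le C/(\alpha-\alpha')$. Cauchy's estimate gives \eqref{eq-lipschitz} on the ball of radius $R$. Let $u(\tau)$ be the solution provided by Theorem~\ref{thm-ck}.

To compare it with the Green's function, change the time variable to
\[
\tau=-\int_\lambda^{\lambda_0}\eta(\lambda')\,d\lambda'.
\]
By Proposition~\ref{prop-input}(iii) this is finite, and $-\tau\asymp(\lambda_0-\lambda)^{1/2}$. Let $\lambda(\tau)$ be the inverse function, and let $\tilde u(\tau)=u_{\lambda(\tau)}$ for small $\tau\le0$. For $\tau<0$ we have $\lambda'(\tau)=\kappa(\tilde u(\tau))$. So \eqref{eq-real-ode} and the linearity of $V$ in $(\nu,\kappa)$ give
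\[
\tilde u(\tau)=u_*+\int_0^\tau V(\tilde u(t))\,dt .
\]
Fix $\alpha_1\in(\beta,\alpha_0)$. For small $\tau\le0$, both $u$ and $\tilde u$ are continuous curves in the ball of radius $R$ in $B_{\alpha_1}$. Apply \eqref{eq-lipschitz} $j$ times to the difference of the two integral equations, descending from $\alpha_1$ to $\beta$ in equal steps. The result is
\[
\|u(\tau)-\tilde u(\tau)\|_\beta\le2R\Bigl(\frac{Mj}{\alpha_1-\beta}\Bigr)^j\frac{|\tau|^j}{j!}\le2R\Bigl(\frac{eM|\tau|}{\alpha_1-\beta}\Bigr)^j .
\]
Letting $j\to\infty$, we find that $u(\tau)=\tilde u(\tau)$ for small $\tau\le0$.

Consequently $\lambda(\tau)$ extends to the holomorphic function $\lambda_0+\int_0^\tau\kappa(u(t))\,dt$. Since $\lambda_0-\lambda(\tau)\asymp\tau^2$ for small $\tau<0$, the function $\lambda_0-\lambda(\tau)$ has a zero of order exactly two at $\tau=0$. Its square root $s$, chosen to be positive for $\tau<0$, is therefore a holomorphic coordinate near $0$. Put $u^s=u(\tau(s))$.
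\end{proof}

\section{The Plancherel Formula}\label{sec-plancherel}

Write $G^s=ke^{u^s}$ and $z=\lambda_0-s^2$. We shall decrease $s_0$ finitely many times, and then take $\varepsilon=s_0^2$. The identity theorem shows that $\overline{u^s}=u^{\bar s}$ and that $u^s$ is continuous off the diagonal. It also shows that $G^s$ is a fundamental solution of $D-z$ for every $s$, and that $G^s=G_z$ when $\Re s>0$, since $z$ then lies outside $[\lambda_0,\infty)$.

If $\lambda=\lambda_0+t^2$ with $0<t<s_0$, then $z$ tends to $\lambda$ from the upper half-plane as $s$ tends to $-it$ from the right. So $G^+_\lambda=G^{-it}$.

For $x$ in a bounded set, the functions $u^s(x,\cdot)-u^s(o,\cdot)$ are bounded in $\cC$ by \eqref{eq-additive} and \eqref{eq-box}, and they are holomorphic in $s$. So the limit $K_\lambda(x,\xi)$ exists, locally uniformly in $x$, and it is nonzero. As a locally uniform limit of solutions, it is a $\lambda$-eigenfunction. This proves part (ii) of Theorem~\ref{thm-main}.

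For a test function $f$, the formulas
\[
\hat f_s(w)=\int_Xe^{u^s(x,w)-u^s(o,w)}f(x)\,dx,\qquad H_f(s)=\langle f,G^sf\rangle
\]
define holomorphic functions of $s$, with values in $\cC$ and in $\C$. (Inner products are linear in the second variable.) The boundary values of $\hat f_{-it}$ are $\hat f(\lambda,\cdot)$.

\begin{proof}[Proof of Theorem~\ref{thm-main}, parts \textup{(i), (iii)} and \textup{(v)}]
The function $\langle f,(D-z)^{-1}f\rangle=H_f(s)$ extends continuously from the upper half-plane to the interval $(\lambda_0-\varepsilon,\lambda_0+\varepsilon)$. By Stone's formula the spectral measure of $f$ is absolutely continuous there, with density $\pi^{-1}\Im H_f(-it)$ on $I$. We shall compute this density.

Outside a bounded set, $G^sf=e^{u^s(o,\cdot)}\hat f_s$. So if $\Re s>0$ and $v^s=\Re u^s$, then
\begin{equation}\label{eq-norm}
\|(D-z)^{-1}f\|^2=\int_X|\hat f_s|^2\,dm_{v^s}+O(1),
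\end{equation}
uniformly in $s$. We may assume that $v^s\in\cU$.

Fix a nonzero test function $p\ge0$. The function $\hat p_0$ is positive and bounded away from zero, so we may assume that $|\hat p_s|$ is bounded away from zero uniformly in $s$. Then \eqref{eq-norm} shows that $m_{v^s}$ is finite when $\Re s>0$. The resolvent identity and Proposition~\ref{prop-measure} now give
\begin{equation}\label{eq-imag}
\Im H_f(s)=\Im z\,\|(D-z)^{-1}f\|^2=\frac{\Im z}{\kappa(v^s)}\,\nu(v^s)\bigl(|\hat f_s|^2\bigr)+O(|\Im z|).
\end{equation}

For small real $s>0$ we have $H_p'(s)=-2s\|(D-z)^{-1}p\|^2$. By \eqref{eq-norm} and Proposition~\ref{prop-input}(iii), it follows that $H_p'(0)<0$. Since $H_p$ is real on the real axis, we may assume that $\Im H_p(-it)>0$ for $0<t<s_0$.

Now let $s\to-it$ from the right in \eqref{eq-imag}. The probability measures $\nu(v^s)$ converge in $\cC^*$ to $\nu_\lambda:=\nu(v^{-it})$. Taking $f=p$, we see that $\Im z/\kappa(v^s)$ converges to $\pi\rho(\lambda)$, where
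\begin{equation}\label{eq-rho}
\rho(\lambda)=\frac{\Im H_p(-it)}{\pi\,\nu_\lambda(|\hat p_{-it}|^2)}>0.
\end{equation}
In particular $\kappa(v^s)\to0$. So the mass of $\nu(v^s)$ on bounded sets tends to zero, and $\nu_\lambda$ is a probability measure on $\partial X$. For general $f$ we obtain
\begin{equation}\label{eq-density}
\frac1\pi\Im H_f(-it)=\rho(\lambda)\int_{\partial X}|\hat f(\lambda,\xi)|^2\,d\nu_\lambda(\xi).
\end{equation}
This is positive for $f=p$, so (i) is proved.

Polarizing \eqref{eq-density} gives
\begin{equation}\label{eq-kernel}
\frac1\pi\Im G_\lambda^+(x,y)=\rho(\lambda)\int_{\partial X}\overline{K_\lambda(x,\xi)}\,K_\lambda(y,\xi)\,d\nu_\lambda(\xi).
\end{equation}
Since $K_\lambda(o,\xi)=1$, it follows that $\Im G^+_\lambda(o,\cdot)=\pi\rho(\lambda)F_\lambda$, and $F_\lambda(o)=1$. The real part of $G_\lambda^+(o,\cdot)$ is a fundamental solution of $D-\lambda$. So by Green's formula the flux of $G_\lambda^+(o,\cdot)$ is $\pi\rho(\lambda)F_\lambda(o)=\pi\rho(\lambda)$. Hence
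\[
\Phi_\lambda=\frac{G_\lambda^+(o,\cdot)}{\sqrt{\pi\rho(\lambda)}},\qquad
F_\lambda=c(\lambda)\Phi_\lambda+\overline{c(\lambda)\Phi_\lambda},\qquad
c(\lambda)=\frac1{2i\sqrt{\pi\rho(\lambda)}}.
\]
Thus $\rho(\lambda)=1/(4\pi|c(\lambda)|^2)$, and (iii) follows from \eqref{eq-density}.

Finally, $v^{-it}=\frac12(u^{it}+u^{-it})$ and $|\hat p_{-it}|^2=\hat p_{it}\hat p_{-it}$ are even analytic functions of $t$, while $\Im H_p(-it)$ is odd with positive derivative at $0$. So (v) follows from \eqref{eq-rho}.
\end{proof}

By (iii), the map in (iv) is an isometry that intertwines $E(J)$ with multiplication by the indicator function of $J$. Its range is therefore a direct integral of closed subspaces of the spaces $L^2(\partial X,\nu_\lambda)$. The next lemma shows that these subspaces are everything, and so completes the proof of Theorem~\ref{thm-main}.

\begin{lemma}
For each $\lambda\in I$, the transforms $\hat f(\lambda,\cdot)$ of the test functions are uniformly dense in $C(\partial X)$.
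\end{lemma}

\begin{proof}
Since $\hat p(\lambda,\cdot)$ has no zeros, it suffices to approximate $\phi\,\hat p(\lambda,\cdot)$ for $\phi\in\cC$. In the manifold case, replace $\phi$ by a smooth average over unit balls. This keeps its boundary values, and makes its first and second derivatives $O(e^{-\beta|x|})$. Put
\[
h^s=(D-z)(\phi\,G^sp)=\phi p+[D,\phi]\,G^sp .
\]
By \eqref{eq-additive}, together with interior elliptic estimates in the manifold case, $h^s$ is locally uniformly continuous in $s$ and
\[
|h^s(x)|\le Ce^{-\beta|x|}e^{v^s(o,x)}.
\]
We claim that if $s_0$ is small, then uniformly in $s$ and $w$,
\begin{equation}\label{eq-tail}
e^{-v^s(o,w)}\int_{|x|\ge N}|G^s(w,x)h^s(x)|\,dx\le Ce^{-\beta N/2}.
\end{equation}
Given $x$, let $q$ be a point of $\Gamma o$ within a bounded distance of the center of the triangle $o,w,x$. Then $|x|\ge|q|+d(q,x)-C$. By \eqref{eq-additive}, if $\|v^s-u_*\|_\beta\le\beta/8$ then
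\[
v^s(o,x)+v^s(x,w)-v^s(o,w)\le2u_*(q,x)+\tfrac\beta4d(q,x)+C.
\]
So the left-hand side of \eqref{eq-tail} is at most
\[
Ce^{-\beta N/2}\sum_qe^{-\beta|q|/2}\int_Xk(w,x)\,e^{2u_*(q,x)}e^{-\beta d(q,x)/4}\,dx,
\]
where $q$ runs over the orbit points near $[o,w]$. By Proposition~\ref{prop-input}(ii) and \eqref{eq-additive}, the integrals are uniformly bounded. The claim follows.

If $\Re s>0$, then $\phi\,G^sp$ and $h^s$ are square-integrable, so $\phi\,G^sp=G^sh^s$. Let $f$ be the product of $h^s$ with a test function that takes values in $[0,1]$ and equals $1$ on $\{|x|\le N\}$. Divide $\phi\,G^sp-G^sf$ by $e^{u^s(o,w)}$, apply \eqref{eq-tail}, and let $w$ tend to the boundary. We obtain $\|\phi\,\hat p_s-\hat f_s\|_\partial\le Ce^{-\beta N/2}$. Now let $s\to-it$, and then let $N\to\infty$.
\end{proof}

As a by-product, the local limit theorems of \cite{Gouezel,LL} extend to all orders.

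\begin{corollary}
For all $x,y\in X$, the heat kernel has a complete asymptotic expansion
\[
e^{-TD}(x,y)\sim e^{-\lambda_0T}\sum_{j\ge0}C_j(x,y)\,T^{-3/2-j}\qquad(T\to\infty).
\]
\end{corollary}

\begin{proof}
The spectrum above $\lambda_0+\varepsilon/2$ contributes $O(e^{-(\lambda_0+\varepsilon/2)T})$. Below that point the spectral kernel is the right-hand side of \eqref{eq-kernel}, which is an odd analytic function of $(\lambda-\lambda_0)^{1/2}$. Apply Watson's lemma.
\end{proof}

\section{The Higher Spectrum}\label{sec-higher}

Our argument gives no explicit value for $\varepsilon$, and it says nothing about the spectrum above $\lambda_0+\varepsilon$. In the group case some restriction of this kind is necessary. The Cayley graph of $\mathbb Z/3*\mathbb Z/3$, with the four nontrivial elements of the factors as generators, is the line graph of the trivalent tree, and $-2$ is an eigenvalue of its adjacency operator. Whether the whole spectrum is absolutely continuous in the manifold case is a question that we leave open.

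\section*{Appendix: Review of the Ancona--Gou\"ezel Inequalities}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

The following theorem is contained in \cite[Sections 2 and 3]{Gouezel} in the group case, and in \cite[Sections 2, 3 and 6]{LL} in the manifold case. Geodesics, distances and spheres in its statement refer to a word metric or to the Riemannian metric. Gou\"ezel works with the series $\sum_jr^j\mu^{*j}(x^{-1}y)$, which equals $r^{-1}G_\lambda(x,y)$ when $r=(1-\lambda)^{-1}$.

\begin{theorem}
The kernel $G_{\lambda_0}$ is finite, off the diagonal in the manifold case. There are constants $C,R,a>0$, independent of $\lambda\in[0,\lambda_0]$, for which the following hold.
\begin{enumerate}[\rm (a)]
\item If $p$ lies on a geodesic from $x$ to $y$, at distance at least $R$ from both, then $C^{-1}\le G_\lambda(x,y)/(G_\lambda(x,p)G_\lambda(p,y))\le C$.
\item If geodesics $[x,x']$ and $[y,y']$ are at distance $l\ge R$ from each other, then $|\square\log G_\lambda|\le Ce^{-al}$.
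\item The sum or integral of $G_{\lambda_0}(o,\cdot)^2$ over any sphere about $o$ of radius at least $1$ is at most $C$.
\item For $x\ne y$, the function $(\lambda_0-\lambda)^{1/2}\,\partial_\lambda G_\lambda(x,y)$ has a finite positive limit as $\lambda\nearrow\lambda_0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop-input}]
We have $G_0\le G_\lambda\le G_{\lambda_0}$, and both extremes are comparable to $k$ at bounded distances. Together with Harnack's inequality, this shows that, uniformly in $\lambda$,
\[
|u_\lambda(x,y)|\le C(1+d(x,y)),\qquad|u_\lambda(x,y)-u_\lambda(x',y)|\le C(1+d(x,x')).
\]
So (a) gives $u_\lambda(x,y)=u_\lambda(x,p)+u_\lambda(p,y)+O(1)$ whenever $(x|y)_p$ is bounded.

Apply this at the two branch points $p,q$ of the tree spanned by a quadruple. Depending on the shape of the tree, $\square u_\lambda$ is either $O(1)$ or $\pm2u_\lambda(p,q)+O(1)$. In either event it is $O(1+|n|)$. If $n$ is large and positive, then $k=1$ at the four pairs of points, and the distance $l$ in (b) is comparable to $n$. Hence $|\square u_\lambda|\le Ce^{-\alpha_0n}$ for some $\alpha_0\in(0,1]$. This proves (i).

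Part (ii) follows by summing (c) over the radii. For (iii), fix $x\ne y$. The resolvent identity and the inequalities above give
\[
\partial_\lambda G_\lambda(x,y)=\int_XG_\lambda(x,w)G_\lambda(w,y)\,dw\asymp\int_Xk(x,w)k(w,y)\,dm_{u_\lambda}(w).
\]
The last integral equals $\eta(\lambda)+O(1)$, so (iii) follows from (d).
\end{proof}

\end{document}
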